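# The optimal arithmetic condition for commuting analytic circle diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two commuting analytic circle diffeomorphisms that are close to rotations and have rationally independent rotation numbers. We find the necessary and sufficient arithmetic condition under which every such pair is analytically linearizable. It is the simultaneous Brjuno condition with $\log$ replaced by $\log\log$, so it allows doubly exponentially small divisors. Under a slightly stronger condition, we prove linearizability with no smallness assumption.

## 1. Introduction and main result

The purpose of this article is to decide which actions of $\mathbb Z^2$ by rotations of the circle are rigid under analytic perturbations that preserve the rotation numbers.

For one diffeomorphism, the question goes back to Arnold [Ar] and Herman [He]. It was settled by Yoccoz [Y3], who showed that Brjuno's condition is necessary and sufficient for local rigidity. For commuting diffeomorphisms with rotation numbers $\alpha_1,\dots,\alpha_m$, the relevant small divisors are
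$$\delta(q):=\max_i\operatorname{dist}(q\alpha_i,\mathbb Z),\qquad \omega(N):=\min_{1\le q\le N}\delta(q).$$
Moser [Mo] proved smooth local rigidity when $\delta(q)\ge cq^{-\tau}$, and Fayad and Khanin [FK] removed the smallness assumption. Under Diophantine conditions, Stolovitch and Zhao [SZ] proved an analytic version of Moser's theorem, as a special case of a theorem on isometric actions on compact manifolds. Brjuno-type sufficient conditions for commuting germs are due to Gramchev and Yoshino [GY] and to Biswas [Bi]. In the other direction, Pérez-Marco [PM2] constructed non-linearizable commuting maps with extremely Liouville rotation numbers. See also the problem list [MY].

These results suggest that the optimal condition is the simultaneous Brjuno condition $\sum_j2^{-j}\log(1/\omega(2^j))<\infty$. This is not the case. Our main result is the following; the precise statements are Theorems 3.1 and 3.2.

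**Theorem 1.1.** *Let $1,\alpha_1,\alpha_2$ be rationally independent. Every commuting pair of analytic circle diffeomorphisms with rotation numbers $\alpha_1,\alpha_2$, sufficiently close to the rotations, is analytically conjugate to the rotations if and only if*
$$\sum_{j\ge0}2^{-j}\log\log\frac1{\omega(2^j)}<\infty.\tag{L}$$

Condition (L) can hold although no element of the group has a Brjuno rotation number (Section 3.2). Rational independence is essential, as pairs of the form $(f,f)$ show.

*Idea of proof.* A KAM scheme only runs into trouble at a strong resonance $q$. There the $q$-th iterates of the generators are close to the identity, and they are nearly time-maps of one holomorphic vector field $X$. We follow the trajectories of $\mathrm iX$ issued from the real axis.

Suppose that one of them stays in the strip of analyticity forever. Then the orbit space of one iterate along it is a whole cylinder $\mathbb C/\mathbb Z$. Another iterate acts on this cylinder by an automorphism, hence by an irrational rotation, and this linearizes the group at once.

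Suppose instead that all of them escape. A flux estimate then shows that $X$ is small on a large set. As a result, the resonance costs a width of order $q^{-1}\log\log(1/\delta(q))$, in place of the usual $q^{-1}\log(1/\delta(q))$.

For the converse we build the action from the deepest resonance outwards, by conformal gluing.

The same dichotomy gives a global result.

**Theorem 1.2.** *Let $1,\alpha_1,\alpha_2$ be rationally independent. Suppose that $\delta(q)\ge\exp(-\exp(q^{1-\vartheta}))$ for some $\vartheta>0$ and all large $q$. Then every commuting pair of orientation-preserving analytic circle diffeomorphisms with these rotation numbers is analytically conjugate to the rotations.*

Several ideas come from earlier work. The $\log\log$ series appears in Pérez-Marco's study [PM1] of single maps without small periodic orbits. The use of orbit cylinders to constrain centralizers goes back to Écalle [Ec] for parabolic germs. It was combined with the perturbed Fatou coordinates of Douady, Lavaurs and Shishikura [Sh] by Cheraghi and Clark [CC], for quadratic polynomials. Our counterexamples are in the spirit of [Y2] and [PM2].

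*Plan of the article.* Section 2 contains the setting and three lemmas. Section 3 gives the precise statements. Section 4 establishes the dichotomy at a strong resonance. Section 5 contains the KAM scheme, and Section 6 the counterexamples.

## 2. Commuting diffeomorphisms and complex strips

### 2.1. Notations

We write $T_a(z)=z+a$ and $B_r=\{|\operatorname{Im}z|<r\}$, and $\|\cdot\|_r$ for the supremum norm on $B_r$. A holomorphic map is *real* if it commutes with complex conjugation.

Let $m\ge2$, and let $1,\alpha_1,\dots,\alpha_m$ be rationally independent. An *$\alpha$-tuple* $F=(F_1,\dots,F_m)$ consists of commuting increasing analytic diffeomorphisms of $\mathbb R$ which commute with $T_1$ and have translation numbers $\alpha_i$. Each $F_i-T_{\alpha_i}$ vanishes somewhere on $\mathbb R$. We set
$$d_r(F):=\max_i\|F_i-T_{\alpha_i}\|_r,$$
with $d_r(F)=\infty$ if some $F_i$ does not extend to $B_r$.

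A *conjugacy* is an increasing analytic diffeomorphism of $\mathbb R$ commuting with $T_1$. The tuple $F$ is *linearizable* if $h^{-1}F_ih=T_{\alpha_i}$ for some conjugacy $h$ and all $i$.

In Sections 2–5, $N$ is an integer larger than a constant $N_0$. Unless stated otherwise, $N_0$ and the constants $C$ depend only on $m$.

### 2.2. Two lemmas from conformal geometry

The first lemma follows from Beurling's projection theorem [GM, Chapter III] and the two-constants theorem.

**Lemma 2.1.** *There is an absolute constant $c_1\in(0,1)$ with the following property. Let $v$ be subharmonic near the disc $|z-z_0|\le R$, with $v\le M$ on this disc and $M\ge0$. If $v\le0$ somewhere on each circle $|z-z_0|=\rho$, $R/2\le\rho\le R$, then $v(z_0)\le(1-c_1)M$.*

Given $0<t\le1$, $\Lambda\ge1$ and $j\in\mathbb Z$, define the rectangles
$$R_j=\{|\operatorname{Re}z-jt|<\tfrac t{10},\ |\operatorname{Im}z|<\Lambda+2\},$$
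$$P_j=\{(j-1)t-\tfrac t{30}<\operatorname{Re}z<jt+\tfrac t{30},\ |\operatorname{Im}z|<\Lambda+1\}.$$

**Lemma 2.2.** *Let $S\ge1$ be an integer and $M=(2S\Lambda/t)^C$, with $C$ a suitable absolute constant. Let $\kappa_j:R_j\to\mathbb C$ be real holomorphic maps with $|\kappa_j-\mathrm{id}|\le\mu\le M^{-2}$ and $\kappa_{j+S}=T_{St}\kappa_jT_{-St}$. Then there are real holomorphic maps $h_j:P_j\to\mathbb C$ such that*
$$|h_j-\mathrm{id}|\le M\mu,\qquad h_{j+S}=T_{St}h_jT_{-St},\qquad h_{j+1}\circ\kappa_j=h_j\ \text{ near }jt.$$

The proof is given in Appendix A.

### 2.3. The cohomological equation

**Definition 2.3.** The tuple $F$ is *$(N,r)$-reduced* if $r\le N$ and $d_r(F)\le\omega(N)N^{-30}$.

**Lemma 2.4.** *Let $F$ be $(N,r)$-reduced, and suppose that $\sigma:=5N^{-1}\log N<r/4$. Then there is a conjugacy $h$ with $\|h-\mathrm{id}\|_r\le N^{-28}$ and $d_{r-4\sigma}(h^{-1}Fh)\le N^{-26}d_r(F)$.*

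*Proof.* Put $\varepsilon=d_r(F)$, $\omega=\omega(N)$, $\varphi_i=F_i-T_{\alpha_i}$ and $\Delta_iu=u\circ T_{\alpha_i}-u$. The commutation relations give
$$\|\Delta_i\varphi_j-\Delta_j\varphi_i\|_{r-\sigma}\le CN\varepsilon^2.$$
For $0<|k|\le N$, choose $i=i(k)=i(-k)$ with $|e^{2\pi\mathrm ik\alpha_i}-1|\ge4\omega$, and put $\hat u(k)=\hat\varphi_i(k)/(e^{2\pi\mathrm ik\alpha_i}-1)$. The resulting real trigonometric polynomial $u$ satisfies $\|u\|_r\le N\varepsilon/\omega$ and $\|u'\|_r\le CN^2\varepsilon/\omega$. For every $j$,
$$\|\varphi_j-\hat\varphi_j(0)-\Delta_ju\|_{r-\sigma}\le CN^2\varepsilon^2/\omega+CN\varepsilon e^{-2\pi N\sigma}\le CN^{-28}\varepsilon.$$
With $h=\mathrm{id}+u$, it follows that $F_jh-hT_{\alpha_j}=\hat\varphi_j(0)+O(N^{-28}\varepsilon)$ on $B_{r-2\sigma}$. Hence
$$h^{-1}F_jh-T_{\alpha_j}=\hat\varphi_j(0)+O(N^{-28}\varepsilon)\quad\text{on }B_{r-4\sigma}.$$
The left side has a real zero, so $\hat\varphi_j(0)=O(N^{-28}\varepsilon)$ as well. ∎

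## 3. Rigidity of $\mathbb Z^m$-actions on the circle

### 3.1. Precise statement of the main theorems

**Theorem 3.1.** *Let $m\ge2$, and suppose that $\alpha$ satisfies* (L). *For every $r>0$ there is $\varepsilon>0$ such that every $\alpha$-tuple with $d_r(F)<\varepsilon$ is linearizable.*

**Theorem 3.2.** *Let $m=2$, and suppose that $\alpha$ does not satisfy* (L). *For all $r,\varepsilon>0$ there is a non-linearizable $\alpha$-tuple with $d_r(F)<\varepsilon$.*

**Theorem 3.3.** *Let $m\ge2$ and $0<\vartheta_0<1$. Suppose that $\log\log(1/\delta(q))\le q^{1-\vartheta_0}$ for all large $q$. Then every $\alpha$-tuple is linearizable.*

We do not claim that (L) is necessary when $m\ge3$, nor that the hypothesis of Theorem 3.3 is optimal.

### 3.2. An example

Let $q_1=2$ and $q_{n+1}=2^{q_n^2}$. Let $\alpha_1$ and $\alpha_2$ be the sums of the $1/q_n$ over odd and even $n$ respectively. The $n$-th truncation of $\alpha$ has least common denominator $q_n$ and lies within $2/q_{n+1}$ of $\alpha$.

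An integer relation between $1,\alpha_1,\alpha_2$ would hold for all large truncations, so it is trivial. Comparing $\alpha$ with the truncation of order $n+1$ gives $\delta(q)\ge2^{-q^2-1}$ for $q_n\le q<q_{n+1}$. Thus Theorem 3.3 applies.

On the other hand, $\delta(q_n)\le2q_n2^{-q_n^2}$. So no integer combination of $\alpha_1$ and $\alpha_2$ is a Brjuno number.

## 4. Properties of strong resonances

In this section we fix $1\le q\le N$ and $p\in\mathbb Z^m$ with $\gcd(q,p_1,\dots,p_m)=1$. We put
$$\delta_i=q\alpha_i-p_i,\qquad \delta=\max_i|\delta_i|,\qquad \ell=\log(1/\delta).$$
We assume that
$$10/N\le r\le N,\qquad \eta:=d_r(F)+\delta\le N^{-20}.\tag{4.1}$$

Let $G_i=F_i^q-p_i$ and $X_i=G_i-\mathrm{id}$. For $a\in\{0,\dots,q-1\}^m$, let $F^a=F_1^{a_1}\circ\dots\circ F_m^{a_m}$. The numbers $a\cdot p/q$ represent all the classes of $\frac1q\mathbb Z/\mathbb Z$.

The functions $X_i$ and $F^a-T_{a\cdot p/q}$ are bounded by $\eta N^2$ on $B_{r-1/N}$. By Cauchy's estimates, their first two derivatives are bounded by $\eta N^5\le N^{-15}$ on $B_{r-2/N}$.

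Since $G_i$ has non-zero translation number $\delta_i$, the function $X_i$ has no real zero. Its integral $\int dx/X_i$ from $x$ to $G_i(x)$ lies in $[\frac12,2]$. Summing along an orbit gives
$$\frac1{2|\delta_i|}\le\int_0^1\frac{dx}{|X_i(x)|}\le\frac2{|\delta_i|}.\tag{4.2}$$

### 4.1. Consequences of commutation

Choose $i_0$ with $|X_{i_0}(0)|$ maximal, and write $X=X_{i_0}$ and $G=G_{i_0}$.

**Lemma 4.1.** *On $B_{r-3/N}$ we have, for all $i$ and $a$,*
$$|X_i\circ F^a-X_i|\le\eta N^5|X_i|,\qquad |X_i|\le2|X|.$$

*Proof.* Since $G_i$ commutes with $F^a$, we have $X_i(F^a(z))=F^a(z+X_i(z))-F^a(z)$. This gives the first estimate.

Put $Y=X_i$. The relation $GG_i=G_iG$ reads
$$Y(z+X(z))-Y(z)=X(z+Y(z))-X(z).$$
By Taylor's formula, $|Y'X-X'Y|\le N^{-15}(|X|^2+|Y|^2)$. So the periodic meromorphic function $w=Y/X$ satisfies $|w'|\le N^{-15}(1+|w|^2)$. Now $|w(0)|\le1$, and every point of the strip is within $2N$ of an integer. Therefore $\arctan|w|\le\pi/4+2N^{-14}$, and $|w|\le2$. ∎

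**Lemma 4.2.** *The conjugacy $h=q^{-m}\sum_a(F^a-a\cdot\alpha)$ satisfies $\|h-\mathrm{id}\|_{r-1/N}\le N^{-18}$. For $2/N\le r'\le r-1/N$,*
$$d_{r'-1/N}(hFh^{-1})\le\max_i\|X_i-\delta_i\|_{r'}.$$

*Proof.* The first estimate is immediate. For the second, the sum over $a_i$ telescopes:
$$h\circ F_i-h-\alpha_i=q^{-m}\sum_{a:\,a_i=0}(X_i-\delta_i)\circ F^a.\qquad∎$$

### 4.2. A complete trajectory linearizes the action

After conjugating by $z\mapsto-z$ if necessary, we assume that $X>0$ on $\mathbb R$.

**Proposition 4.3.** *Suppose that a solution of $\gamma'=\mathrm iX(\gamma)$ with $\gamma(0)\in\mathbb R$ remains in $B_{r-4/N}$ for all $t\ge0$. Then $F$ is linearizable.*

*Proof.* Since $\gamma(-t)=\overline{\gamma(t)}$, the solution remains in $B_{r-4/N}$ for all real $t$. Let $\phi^s$ be the flow of $X$ in complex time. For $z\in B_{r-7/(2N)}$ and $|s|\le20$, it is defined and
$$\phi^s(z)=z+sX(z)\big(1+O(N^{-15})\big).$$
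Hence $\Gamma(s+\mathrm it):=\phi^s(\gamma(t))$ is a real holomorphic map on the vertical strip $|s|<20$. It satisfies $\Gamma'=X\circ\Gamma\ne0$.

Let $X(z)\neq0$. By Lemma 4.1 and Rouché's theorem, the equation $\phi^s(z)=G_i(z)$ has exactly one solution with $|s|<3$. This solution is holomorphic in $z$ and equals $X_i(z)/X(z)+O(N^{-15})$.

Fix $i\ne i_0$ and put $H=G_i$. We obtain real holomorphic maps $\tilde G,\tilde H$ on $|\operatorname{Re}\zeta|<15$ such that
$$\Gamma\tilde G=G\Gamma,\qquad\Gamma\tilde H=H\Gamma,\qquad\tilde G=T_1+O(N^{-15}),\qquad|\tilde H-\mathrm{id}|<3.$$
They commute on the real axis, and hence on $|\operatorname{Re}\zeta|<10$.

Glue by $\tilde G$ the two sides of the region between $\mathrm i\mathbb R$ and $\tilde G(\mathrm i\mathbb R)$. The map $x+\mathrm iy\mapsto(1-x)\mathrm iy+x\tilde G(\mathrm iy)$, $0\le x\le1$, induces a quasiconformal homeomorphism from $\mathbb C/\mathbb Z$ onto the resulting surface. This surface is therefore isomorphic to $\mathbb C/\mathbb Z$. The isomorphism can be chosen compatible with complex conjugation. It lifts to a real holomorphic function $\Phi$ on $|\operatorname{Re}\zeta|<10$, with $\Phi'>0$ on the real axis and $\Phi\circ\tilde G=\Phi+1$.

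The map $\tilde H$ commutes with $\tilde G$ and moves points a bounded distance. So it induces a holomorphic self-map of $\mathbb C/\mathbb Z$ which fixes both ends and is homotopic to the identity. Such a map is a translation. Thus $\Phi\circ\tilde H=\Phi+\theta$ for some $\theta\in\mathbb R$.

The function $\Phi\circ\Gamma^{-1}$ is defined on a real interval. By the relation $\Psi\circ G=\Psi+1$, it extends to an analytic diffeomorphism $\Psi$ of $\mathbb R$. By analyticity, $\Psi\circ H=\Psi+\theta$ on all of $\mathbb R$.

The translation numbers of $G$ and $H$ are rationally independent, so $\theta$ is irrational. A homeomorphism of $\mathbb R$ commuting with $T_1$ and $T_\theta$ is a translation. Hence $\Psi$ conjugates $T_1,F_1,\dots,F_m$ to translations, and a constant multiple of $\Psi$ linearizes $F$. ∎

### 4.3. Estimate in the non-linearizable case

**Proposition 4.4.** *There are absolute constants $c,C_0>0$ with the following property. If $F$ is not linearizable and $C_0/q\le\sigma\le r-C_0/q$, then*
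$$\|X_i\|_{r-\sigma}\le C_0\,\delta\,\exp\big(\ell e^{-cq\sigma}\big),\qquad1\le i\le m.$$

*Proof.* On $\mathbb R$ the field $\mathrm iX$ points upwards, so a trajectory issued from $\mathbb R$ never returns to $\mathbb R$. By Proposition 4.3, each such trajectory reaches the line $\operatorname{Im}z=r-4/N$.

Let $U\subset\mathbb C/\mathbb Z$ be the open set they sweep before reaching this line, and put $I=\int_0^1dx/X$. For $z\in U$ on the trajectory issued from $x$, define
$$\xi(z)=\int_0^x\frac{dx'}{X(x')}\in\mathbb R/I\mathbb Z.$$
The form $\operatorname{Re}(dz/X)$ is closed and vanishes along the trajectories. Hence $d\xi=\operatorname{Re}(dz/X)$ on $U$.

Let $\mathcal C$ be a finite union of smooth curves separating the real circle from the top line. Then $\xi$ maps $\mathcal C\cap U$ onto $\mathbb R/I\mathbb Z$. With (4.2), this gives the flux inequality
$$\frac1{2\delta}\le I\le\int_{\mathcal C}\frac{|dz|}{|X|}.\tag{4.3}$$

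Put $R=4/q$. Let $2R\le\operatorname{Im}z_0\le r-3R$ and $R/2\le\rho\le R$, and let $\mu$ be the minimum of $|X|$ on the circle $|z-z_0|=\rho$. For each class $k/q\in\frac1q\mathbb Z/\mathbb Z$, choose $a$ with $a\cdot p/q\equiv k/q$, and take the image of the circle under $F^a$.

Consecutive images intersect, because they are very close to circles of radius at least $2/q$ whose centers are $1/q$ apart. Their union $\mathcal C$ therefore separates the real circle from the top line. Its length is at most $16\pi$, and $|X|\ge\mu/2$ on it by Lemma 4.1. So (4.3) gives $\mu\le64\pi\delta$.

Let $v=\log(|X|/(64\pi\delta))$, and let $M(y)$ be the maximum of $\max(v,0)$ on $\overline{B_y}$. By periodicity, symmetry and the maximum principle, it is attained on $\operatorname{Im}z=y$. Lemma 2.1 yields
$$M(y)\le(1-c_1)M(y+R),\qquad2R\le y\le r-3R.$$
Since $M(r-2R)\le\ell$, iteration gives $M(r-\sigma)\le\ell e^{-cq\sigma}$. We conclude with $|X_i|\le2|X|$. ∎

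## 5. KAM scheme – Proof of Theorems 3.1 and 3.3

We call $N$ *resonant* if $\omega(2N)<\omega(N)N^{-50}$. In that case $\omega(2N)=\delta(q)$ for some $N<q\le2N$. The corresponding vector $(q,p)$ is primitive, since otherwise a divisor of $q$ would have a smaller $\delta$. We set
$$\mathcal L(N)=\begin{cases}\log\log(1/\omega(2N))&\text{if }N\text{ is resonant},\\0&\text{otherwise},\end{cases}\qquad s(N)=C_1\frac{\log N+\mathcal L(N)}N,$$
where $C_1$ is a sufficiently large constant.

### 5.1. One KAM step

**Proposition 5.1.** *Let $F$ be $(N,r)$-reduced and not linearizable, with $s(N)<r/2$. Then there is a conjugacy $h$ with $\|h-\mathrm{id}\|_{r-s(N)}\le N^{-15}$ such that $h^{-1}Fh$ is $(2N,r-s(N))$-reduced.*

*Proof.* After two applications of Lemma 2.4, we may assume that
$$d_{r_1}(F)\le\omega(N)N^{-82},\qquad r_1=r-40N^{-1}\log N.$$
If $N$ is not resonant, this is at most $\omega(2N)(2N)^{-30}$, and we are done.

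If $N$ is resonant, we apply Section 4 with $2N$ and $r_1$ in place of $N$ and $r$. Here $\delta=\omega(2N)$ and $\eta\le2N^{-50}$. Take $\sigma=(C_0+c^{-1}\log\ell)/q$ and $r_2=r_1-\sigma$. Proposition 4.4 gives $\|X_i\|_{r_2}\le C\delta$.

By Lemma 4.1 and Cauchy's estimate,
$$|X_i(z+k/q)-X_i(z)|\le\delta N^{-40}\quad\text{on }B_{r_2-2/N},\quad k\in\mathbb Z.$$
So $X_i$ is within $\delta N^{-40}$ of the $1/q$-periodic function $q^{-1}\sum_{k=0}^{q-1}X_i(\cdot+k/q)$. The Fourier series of this function contains only multiples of $q$. It is therefore within $\delta N^{-40}$ of a constant on $B_{r_3}$, where $r_3=r_2-8N^{-1}\log N$.

Since $X_i$ takes the value $\delta_i$ on $\mathbb R$, we obtain $\|X_i-\delta_i\|_{r_3}\le4\delta N^{-40}$. Lemma 4.2 now produces a $(2N,r_3-1/N)$-reduced tuple. The total loss of width is at most $s(N)$ if $C_1$ is large. ∎

### 5.2. Convergence

**Proposition 5.2.** *If $F$ is $(N,r)$-reduced and $\sum_{j\ge0}s(2^jN)<r/4$, then $F$ is linearizable.*

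*Proof.* Suppose that it is not. Then Proposition 5.1 can be applied indefinitely. It gives conjugacies $h_j$ with $\|h_j-\mathrm{id}\|_{3r/4}\le(2^jN)^{-15}$. Since $r\ge1/N$, Cauchy's estimates show that $h_0\circ\dots\circ h_j$ converges on $B_{r/2}$ to a conjugacy. This conjugacy linearizes $F$, a contradiction. ∎

*Proof of Theorem 3.1.* By (L), we have $\sum_js(2^j)<\infty$. Choose a power of two $N\ge\max(N_0,r)$ with $\sum_js(2^jN)<r/4$, and take $\varepsilon=\omega(N)N^{-30}$. ∎

### 5.3. Crossing an arbitrary resonance

For the global theorem we must also cross resonances whose cost exceeds the available width. In the rest of this section $0<\vartheta<1$ is fixed, and $N_0$ may depend on it.

**Proposition 5.3.** *There is $K=K(\vartheta)\ge200$ with the following property. In the setting of Section 4, suppose that $qr\ge K$, that $\delta\le N^{-K}$, and that $F$ is not linearizable. Then $F$ is conjugate to an $(N',N'^{-\vartheta/2})$-reduced tuple, where $N'=\lfloor\delta^{-1/100}\rfloor$.*

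*Proof.* Let $\nu=\vartheta/1000$. Take $K\ge\max(4C_0,10/\nu)$ with $e^{-cK/4}\le\nu/2$. Then $1/r\le N\le\delta^{-\nu/10}$.

We apply Proposition 4.4 with $\sigma=r/4$, and then Lemma 4.2. After a conjugacy, we may thus assume that $d_{r/2}(F)\le\delta^{1-\nu}$. For this new tuple, choose $i$ with $|\delta_i|=\delta$, and put
$$X=F_i^q-p_i-\mathrm{id},\qquad I=\int_0^1\frac{dx}{X}.$$
Then $\|X\|_{r/3}\le\delta^{1-2\nu}$, and $|I|\le2/\delta$ by (4.2).

The solution of $\Gamma'=I\,X(\Gamma)$ with $\Gamma(0)=0$ is a conjugacy. Since $|IX|\le2\delta^{-2\nu}$, it extends to $B_{r'}$, $r'=\delta^{3\nu}$, with values in $B_{r/5}$.

The map $\tilde F_j=\Gamma^{-1}F_j\Gamma$ satisfies
$$\tilde F_j'=\frac{F_j'\,X}{X\circ F_j}\circ\Gamma,\qquad\text{and}\qquad\frac{X(F_j(z))}{X(z)}=\int_0^1F_j'(z+sX(z))\,ds$$
by commutation. So $\tilde F_j'$ extends to $B_{r'}$, where it equals $1+O(N^2\delta^{2-3\nu})$. It follows that $d_{r'}(\tilde F)\le\delta^{3/2}$.

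Finally, let $1\le k\le N'$. If $q$ divides $k$, then $\delta(k)\ge\delta$. Otherwise $\delta(k)\ge1/(2q)\geq\delta$. Hence $\omega(N')\ge\delta$ and $\delta^{3/2}\le\omega(N')N'^{-30}$. Also $r'\ge N'^{-\vartheta/2}$. ∎

### 5.4. Reduction to a perturbation

**Lemma 5.4.** *Let $F$ be any $\alpha$-tuple, and let $r,\varepsilon>0$. There is an $\alpha'$-tuple $F'$ with $d_r(F')<\varepsilon$ which is linearizable if and only if $F$ is. The vector $(1,\alpha')$ is proportional to $A(1,\alpha)$ for some $A\in GL_{m+1}(\mathbb Z)$.*

*Proof.* In this proof the constants depend on $F$. Let $f=F_1$, and let $p_n/q_n$ be the convergents of $\alpha_1$. Put
$$G_n=f^{q_n}-p_n,\qquad l_n=|G_n-\mathrm{id}|,\qquad M_n=\max_{\mathbb R}l_n.$$
We use the following classical real estimates [Y1; Y3, Section 3]. First, $M_n\to0$ and $|\log DG_n|\le CM_n^{1/2}$. Second, for $x\in\mathbb R$ and $0\le j\le q_{n+1}$,
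$$\sum_{k<q_{n+1}}l_n(f^kx)\le1,\qquad Df^j(x)\le C\frac{l_n(f^jx)}{l_n(x)},\qquad|D\log Df^j(x)|\le C\frac{M_n^{1/2}}{l_n(x)}.$$

Put $\lambda=G_n(0)$ and fix $R$. We claim that, for large $n$ and $0\le j\le q_{n+1}$, the iterate $f^j$ extends to the disc $\mathcal D=\{|z|<R|\lambda|\}$, and that $|\lambda\,D\log Df^j|\le C'M_n^{1/2}$ there.

Suppose that this holds for all $k<j$. Then $|Df^k|\le2Df^k(0)$ on $\mathcal D$, so $f^k(\mathcal D)$ has diameter $O(RM_n)$. Hence $f^j$ is defined on $\mathcal D$. Its Schwarzian derivative satisfies
$$|\lambda^2\mathcal Sf^j|\le C\sum_{k<j}|\lambda Df^k|^2\le CM_n.$$
The function $y=D\log Df^j$ solves $y'=\mathcal Sf^j+y^2/2$, with $|\lambda y(0)|\le CM_n^{1/2}$. Integrating along rays proves the claim for $j$.

Put $H_1=G_{n+1}$. For $i\ge2$, choose $0\le j_i<q_{n+1}$ and $k_i\in\mathbb Z$ with
$$|\alpha_i+j_i\alpha_1+k_i|\le|q_n\alpha_1-p_n|,$$
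and put $H_i=F_if^{j_i}+k_i$. The maps $G_n,H_1,\dots,H_m$ form a basis of the group generated by $T_1$ and $F$. By Denjoy's theorem, this group is topologically conjugate to a group of translations. So $H_i(x)$ always lies between $G_n^{-1}(x)$ and $G_n(x)$.

Rescale these maps by $z\mapsto z/\lambda$, and denote the results by $\tilde G_n$ and $\tilde H_i$. By the claim, their nonlinearities tend to $0$ locally uniformly on $\mathbb C$. Hence $\tilde G_n\to T_1$. On any compact real interval we have $|\tilde H_i-\mathrm{id}|\le2$ for large $n$, so also $\tilde H_i-T_{\tilde H_i(0)}\to0$.

Apply Lemma 2.2 with $t=S=1$, $\Lambda=r+10$ and $\kappa_0=T_1\tilde G_n^{-1}$. It gives real holomorphic maps $\Phi_n$ with $\Phi_n\tilde G_n=\Phi_n+1$. By this relation they extend to analytic diffeomorphisms of $\mathbb R$. They also extend to $\{|\operatorname{Re}z|<10,\ |\operatorname{Im}z|<r+5\}$, where they tend to the identity. For large $n$, the maps $F_i'=\Phi_n\tilde H_i\Phi_n^{-1}$ have the required properties. ∎

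*Proof of Theorem 3.3.* Suppose that $F$ is not linearizable. Let $\vartheta=\vartheta_0/3$, and fix $N\ge\max(N_0,K)$. By Lemma 5.4 we may assume that $d_K(F)\le N^{-K-30}$.

The change of basis transforms an integer vector within $\delta'$ of $q'(1,\alpha')$ into one within $C\delta'$ of the line $\mathbb R(1,\alpha)$, with norm comparable to $q'$. So the new rotation numbers satisfy
$$\log\log(1/\delta(q))\le q^{1-2\vartheta}\quad\text{for all large }q.\tag{5.1}$$

If $\omega(N)\ge N^{-K}$, then $F$ is $(N,K)$-reduced. Otherwise Proposition 5.3 applies, with $r=K$ and a denominator $q$ realizing $\omega(N)$. In both cases we obtain an $(N,r)$-reduced tuple, for a possibly larger $N$, with $r\ge N^{-\vartheta/2}$.

From such a tuple we can always obtain another one with $N$ at least doubled.

- If $\mathcal L(N)\le N^{1-\vartheta}$, then $s(N)\le2C_1N^{-\vartheta}$. Proposition 5.1 applies, and $r-s(N)\ge(2N)^{-\vartheta/2}$.
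- If $\mathcal L(N)>N^{1-\vartheta}$, then $N$ is resonant, $qr\ge K$ and $\delta\le(2N)^{-K}$. Proposition 5.3 applies with $2N$ in place of $N$.

So $N$ can be taken arbitrarily large. By (5.1), we then have $\sum_js(2^jN)=O(N^{-\vartheta})<r/4$. This contradicts Proposition 5.2. ∎

## 6. Non-linearizable pairs – Proof of Theorem 3.2

Now $m=2$, condition (L) fails, and $r,\varepsilon>0$ are given. Constants may depend on $\alpha$ and $r$. For $a\in\mathbb Z^3$, put $\tau(a)=a\cdot(1,\alpha_1,\alpha_2)$.

### 6.1. Sequences in the construction

Write $\ell(q)=\log(1/\delta(q))$. Call $q$ *strong* if $\log\ell(q)\ge\sqrt q$ and the vector $(q,p_1,p_2)$ is primitive, where $p_i$ is the integer nearest to $q\alpha_i$.

A denominator realizing $\omega(2^j)$ is either strong or satisfies $\log\ell(q)\le2^{j/2}$. Since (L) fails, the sum of $q^{-1}\log\ell(q)$ over strong $q$ diverges. For large strong $q<q'$, we have $1\le q'\delta(q)+q\delta(q')$, so that $q'\ge1/(2\delta(q))\ge e^q$.

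Keeping every tenth strong denominator, from a suitable one on, we obtain $q_1<q_2<\cdots$ with $q_1$ as large as we wish and
$$\sum_n\frac{\log\ell_n}{q_n}=\infty,\qquad q_{n+1}\ge E_n^2,\qquad E_n:=\max\big(\delta_n^{-1},\exp\exp(8q_n^2)\big).$$
Here $\delta_n=\delta(q_n)$ and $\ell_n=\ell(q_n)$. Define
$$r_1=r,\qquad r_{n+1}=\max\Big(\frac{r_n}2,\ r_n-\frac{\log\ell_n}{100q_n}\Big),\qquad\beta_n=q_n^{-2/3}.$$
Then $r_n\to0$ and $\beta_n\le r_{n+1}/100$.

Let $\pi_n:\mathbb Z^3\to\mathbb Z$ be the scalar product with the $n$-th primitive vector $(q_n,p_{n,1},p_{n,2})$. Put $L_n=\ker\pi_n$ and $L_0=\mathbb Z(1,0,0)$. We have
$$|\tau(a)-\pi_n(a)/q_n|\le C|a|\delta_n/q_n.\tag{6.1}$$

Let $b_n$ generate $L_{n-1}\cap L_n$. Thus $b_1=0$, and $|b_n|\le Cq_{n-1}q_n$ for $n\ge2$. The level $n$ is *straight* if $b_n\in L_{n+1}$, and *turning* otherwise.

We choose elements $e_n\in L_{n-1}$ with $\pi_n(e_n)>0$ and $|e_n|\le q_n$, as follows. Take $e_1=(1,0,0)$. If $n$ is turning, take $e_{n+1}=\pm b_n$. If $n$ is straight, take a vector of $L_n\setminus L_{n+1}$ of norm $O(q_n)$.

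Consider actions $g$ of $\mathbb Z^3$ on $\mathbb R$ which are conjugate to $a\mapsto T_{\tau(a)}$ by an increasing analytic diffeomorphism. We say that $g$ has *property* $(\mathcal P_n)$ if the following three conditions hold.

1. $\|g_a-T_{\tau(a)}\|_{r_n}\le\delta_n^{1/2}$ for $|a|\le q_n^2$.
2. $\|g_a-T_{\tau(a)}\|_{q_n}\le\delta_n^{1/2}$ for $|a|\le q_n^2$ with $a\in L_{n-1}$.
3. $g_{e_n}=T_{\tau(e_n)}$.

The action by translations has all these properties.

### 6.2. One step of the construction

**Proposition 6.1.** *Let $g$ have property $(\mathcal P_{n+1})$. There is an increasing analytic diffeomorphism $k$ of $\mathbb R$ such that $f=k^{-1}gk$ has property $(\mathcal P_n)$. Moreover:*

*(a) $k^{-1}$ extends to $\{|\operatorname{Re}z|\le2,\ |\operatorname{Im}z|\le r_{n+1}-3\beta_n\}$, where it is within $\exp(-q_n^{1/3})$ of the identity in the $C^1$ norm;*

*(b) for an element $a^{(n)}$ independent of $g$, with $|a^{(n)}|\le q_n^2$ and $|\tau(a^{(n)})|=\delta_n$, and for $z_n=\mathrm ir_{n+1}$, we have $|f_{a^{(n)}}(z_n)-z_n|\ge q_n\delta_n$.*

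*Proof.* Write $Q,\delta,\ell,\beta,E,\pi$ for the data of level $n$. Put $\mu=\delta_{n+1}^{1/2}$, so that $\mu\le e^{-E^2}$, and put $D_a=g_a-T_{\tau(a)}$.

*Step 1: combinatorics.* Let
$$S=\pi(e_n),\qquad t=\tau(e_n)/S,\qquad\theta(a)=\tau(a)-t\pi(a).$$
By (6.1), $t=Q^{-1}+O(\delta)$, and $|\theta(a)|\le Q^C\delta$ for $|a|\le Q^2$. If moreover $a\in L_{n-1}$, then $S\theta(a)$ is the image under $\tau$ of $Sa-\pi(a)e_n\in\mathbb Zb_n$. Applying (6.1) at level $n+1$, we get
$$|\theta(a)|\le Q^C\delta_{n+1}\quad\text{if }n\text{ is straight},\ a\in L_{n-1},\ |a|\le Q^2.\tag{6.2}$$

Let $\pi(L_{n-1})=s\mathbb Z$ with $s>0$, so that $s$ divides $S$. Choose $u\in\mathbb Z^3$ and $u'\in L_{n-1}$, of norm at most $Q^C$, with $\pi(u)=1$ and $\pi(u')=s$. For $j=j_0+j_1s+j_2S$, with $0\le j_0<s$ and $0\le j_1<S/s$, put
$$a_j=j_0u+j_1u'+j_2e_n.$$
Then $\pi(a_j)=j$. For $|a|\le Q^2$, the vectors
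$$w(a,j)=a+a_j-a_{j+\pi(a)}\in L_n,\qquad v_j=a_j-a_{j+1}$$
are $S$-periodic in $j$ and have norm at most $Q^C\le q_{n+1}$. If $a\in L_{n-1}$, then $w(a,j)\in\mathbb Zb_n$.

*Step 2: the model vector field.* Let
$$\rho=r_{n+1}-\beta,\qquad W(z)=2e^{-2\pi\rho/t}\cos(2\pi z/t),\qquad K=\lfloor\ell^{1/2}\rfloor,$$
where $\pi$ in these formulas is the usual constant. Define
$$V=c_0e^W\ \text{ if }n\text{ is straight},\qquad V=c_0(1+W/K)^K\ \text{ if }n\text{ is turning}.$$
The constant $c_0=1+O(e^{-2\pi\rho/t})$ is fixed by $\int_0^tdx/V=t$. Let $\phi^s$ be the complex flow of $V$, and let $\Psi(z)=\int_0^zd\zeta/V$. On $\mathbb R$ we have $\Psi\circ T_t=\Psi+t$ and $\Psi\circ\phi^s=\Psi+s$.

Since $\log\ell\ge\sqrt Q$, we have $|W|\le\ell^{1/10}$ on $B_{r_n+\beta}$. Also $|W|\le e^{7Q^2}$ on $B_{Q+3}$. Consequently:

- on $B_{r_n+\beta}$, $|V^{\pm1}|\le\delta^{-1/10}$;
- on $B_{Q+3}$, $|V^{\pm1}|\le E$ in the straight case, and $|V|\le\delta^{-1/10}\le E$ in the turning case.

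So $\Psi$ extends to $B_{r_n+\beta}$, and to $B_{Q+3}$ in the straight case, with values in $B_{q_{n+1}}$.

Take $\Lambda=Q$ in the definition of $R_j$ and $P_j$. On $R_j$ we have $\operatorname{Re}W\ge0.8\,e^{2\pi(|\operatorname{Im}z|-\rho)/t}$. In both cases this gives
$$|V|\ge c_0\big(1+0.8\,e^{2\pi(|\operatorname{Im}z|-\rho)/t}\big)\quad\text{on }R_j.\tag{6.3}$$
Integrating along vertical lines, we see that $\Psi$ extends to $R_j$, and that $|\operatorname{Im}\Psi|\le\rho+3t<r_{n+1}$ there.

*Step 3: gluing.* Put $\Psi_j=\Psi-\tau(a_j)$. By the last estimate and condition 1 of $(\mathcal P_{n+1})$, we can define on $R_j$
$$\kappa_j(z)=\phi^{D_{v_j}(\Psi_j(z))}(z).$$
Then $|\kappa_j-\mathrm{id}|\le\mu E$, and $\Psi_{j+1}\kappa_j=g_{v_j}\Psi_j$ on the real axis. Since $\Psi_{j+S}T_{St}=\Psi_j$, Lemma 2.2 applies. It gives maps $h_j$ with $|h_j-\mathrm{id}|\le\mu^{1/2}$.

Define $k$ by
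$$k\circ h_j=g_{a_j}\circ\Psi_j\quad\text{on }P_j\cap\mathbb R.$$
These definitions agree on overlaps, because $g_{a_{j+1}}\Psi_{j+1}\kappa_j=g_{a_j}\Psi_j$. The map $k$ is analytic, has positive derivative, and satisfies $kT_{St}=g_{e_n}k$. So it is a diffeomorphism of $\mathbb R$, and $f=k^{-1}gk$ satisfies condition 3 of $(\mathcal P_n)$.

*Step 4: estimates.* Let $|a|\le Q^2$. We have $g_ag_{a_j}=g_{a_{j+\pi(a)}}g_{w(a,j)}$. Hence, on the real points of a slightly smaller $P_j$,
$$f_a\circ h_j(z)=h_{j+\pi(a)}\Big(t\pi(a)+\phi^{\,\theta(a)+D_{w(a,j)}(\Psi_j(z))}(z)\Big).\tag{6.4}$$
Wherever the right side is holomorphic, it continues $f_a$ analytically. The continuations on neighbouring rectangles agree, since they agree on $\mathbb R$.

On $B_{r_n+\beta/2}$, the term $D_{w(a,j)}\circ\Psi_j$ is defined and at most $\mu$, by condition 2 of $(\mathcal P_{n+1})$. So the flow in (6.4) moves points by at most $Q^C\delta^{9/10}$. This proves condition 1.

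Now let $a\in L_{n-1}$, and consider $B_{Q+1/2}$.

- If $n$ is turning, then $w(a,j)\in\mathbb Ze_{n+1}$. So $D_{w(a,j)}\equiv0$, by condition 3 of $(\mathcal P_{n+1})$, and $\Psi$ does not appear in (6.4). The flow again moves points by at most $Q^C\delta^{9/10}$.
- If $n$ is straight, then $\Psi$ is defined on this strip. By (6.2), the flow moves points by at most $2\mu E$.

This proves condition 2.

For (a), note that $|W|\le2e^{-3Q^{1/3}}$ on $B_{\rho-\beta/2}$. Hence $\Psi-\mathrm{id}=O(e^{-3Q^{1/3}})$ there. Moreover $k\circ h_j=\Psi+D_{a_j}\circ\Psi_j$, and $|a_j|\le q_{n+1}$ for $|j|\le4Q$. Assertion (a) follows from Cauchy's estimates.

For (b), take for $a^{(n)}$ one of the vectors $(-p_{n,1},Q,0)$ and $(-p_{n,2},0,Q)$, with $|\tau(a^{(n)})|=\delta$. It lies in $L_n$. By (6.4),
$$f_{a^{(n)}}(z_n)-z_n=\tau(a^{(n)})V(z_n)(1+o(1))+O(\mu^{1/2}).$$
By (6.3), $|V(z_n)|\ge e^{Q^{1/3}}$. This proves (b). ∎

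### 6.3. Convergence

For each $J$, let $g^{(J)}$ be the action by translations, and apply Proposition 6.1 for $n=J-1,\dots,1$. This gives actions $g^{(n)}=k_n^{-1}g^{(n+1)}k_n$, all depending on $J$.

Since $g^{(1)}_{(1,0,0)}=T_1$, the other two generators of $g^{(1)}$ form an $\alpha$-tuple with $d_r\le\delta_1^{1/2}$. We let $J\to\infty$ along a subsequence, using Montel's theorem and a diagonal argument. We obtain an $\alpha$-tuple $F$, with $d_r(F)\le\delta_1^{1/2}<\varepsilon$ if $q_1$ is large.

We also obtain limit maps $k_n^{-1}$ and $g^{(n)}_{a^{(n)}}$ satisfying (a), (b) and condition 1. If $F_a$ denotes the action of $\mathbb Z^3$ generated by $T_1$ and $F$, then on the real interval $(-\frac12,\frac12)$,
$$F_{a^{(n)}}\circ U_n=U_n\circ g^{(n)}_{a^{(n)}},\qquad U_n:=k_1^{-1}\circ\dots\circ k_{n-1}^{-1}.\tag{6.5}$$

It remains to show that $F$ is not linearizable. Put $r_n^*=\min_{l<n}(r_{l+1}-4\beta_l)$, so that $r_n/2\le r_n^*\le r_n$.

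We claim that $r_{n+1}\le r_n^*$ for infinitely many $n$. Otherwise $r^*_{n+1}\ge r_n^*-4\beta_n$ for all $n\ge n_0$. This would give $r_n^*\ge r_{n_0}/2-8\beta_{n_0}>0$ for all these $n$, which contradicts $r_n\to0$.

For such an $n$, assertion (a) shows that $U_n$ is holomorphic on the rectangle
$$\{|\operatorname{Re}z|<1,\ |\operatorname{Im}z|<r_{n+1}+\beta_n\},$$
with $|U_n'-1|\le1/2$. In particular $U_n$ maps this rectangle into $B_{3r_{n+1}}$.

Suppose that $F$ is linearizable. Then there are $\rho_0,C>0$ such that $\|F_a-\mathrm{id}\|_{\rho_0}\le C|\tau(a)|$ whenever $|\tau(a)|$ is small. For large $n$ as above, $3r_{n+1}<\rho_0$. So (6.5) continues analytically up to the point $z_n$, and (b) gives
$$C\delta_n\ge\big|F_{a^{(n)}}(U_n(z_n))-U_n(z_n)\big|\ge\tfrac12\big|g^{(n)}_{a^{(n)}}(z_n)-z_n\big|\ge\tfrac12q_n\delta_n.$$
This is impossible for large $n$. Theorem 3.2 is proved. ∎

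## Appendix A. Proof of Lemma 2.2

Let $\psi$ be a smooth function equal to $0$ on $(-\infty,-\frac1{12}]$ and to $1$ on $[-\frac1{20},\infty)$. On $P_j$, put
$$\chi_j(z)=z+\psi\big((\operatorname{Re}z-jt)/t\big)(\kappa_j(z)-z).$$
By Cauchy's estimates, $\chi_j$ is $O(\mu/t)$-close to the identity in the $C^1$ norm. It is holomorphic outside the zone $Z_j\subset P_j$ where $-\frac t{12}\le\operatorname{Re}z-jt\le-\frac t{20}$. The set $\chi_j(P_j)$ does not meet $\chi_l(Z_l)$ for $l\ne j$.

Let $b$ be the Beltrami coefficient equal to that of $\chi_j^{-1}$ on each $\chi_j(Z_j)$, and to $0$ elsewhere. It is symmetric with respect to $\mathbb R$, is $St$-periodic, and satisfies $\|b\|_\infty\le C\mu/t$.

Let $h$ be the quasiconformal homeomorphism of $\mathbb C$ with coefficient $b$ that fixes $0$ and $St$ [Ah]. It commutes with $T_{St}$ and with complex conjugation. The maps $h_j=h\circ\chi_j$ are holomorphic. Near $jt$ we have $\chi_j=\kappa_j$ and $\chi_{j+1}=\mathrm{id}$, so $h_{j+1}\kappa_j=h_j$ there.

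If $b\neq0$, consider the normalized solutions with coefficients $\lambda b/(2\|b\|_\infty)$, $|\lambda|<1$. They depend holomorphically on $\lambda$. They are $3$-quasiconformal, and hence bounded by $CSt(1+|z|/St)^3$. The Schwarz lemma gives
$$|h(z)-z|\le C\|b\|_\infty\,St\,(1+|z|/St)^3.$$
Together with the periodicity of $h-\mathrm{id}$, this yields $|h_j-\mathrm{id}|\le M\mu$. ∎
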